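\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\title{Non-positive curvature of complete\\ projective special real manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every complete projective special real manifold is a Hadamard manifold with
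sectional curvature in $[-\frac12,0]$. These are the bounds that Wilson conjectured for K\"ahler cones.
We also classify the maximal projective special real manifolds which satisfy them in terms of the complete
ones, and show that all others have unbounded curvature. The lower bound extends to G\aa rding hyperbolic
polynomials of any degree. As applications, Wilson's bounds hold for three-dimensional complete intersections of ample divisors
in products of projective spaces, his lower bound holds for such complete intersections in all
higher dimensions, and the extended K\"ahler moduli space of a Calabi--Yau threefold is CAT(0) whenever it is complete.
\end{abstract}

\tableofcontents

\section*{Introduction}
A projective special real manifold is a connected open piece $\cH$ of a cubic level set
$\{h=1\}\subset\bR^{n+1}$ on which $-\p^2h$ induces a Riemannian metric. Such manifolds are
the target spaces of vector multiplet scalars in five-dimensional supergravity \cite{GST}, and the complete
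ones give rise to complete quaternionic K\"ahler manifolds \cite{CHM}. Cort\'es, Dyckmanns and Lindemann
\cite{CDL} listed the complete surfaces. Cort\'es, Nardmann and Suhr \cite{CNS} then showed
that $\cH$ is complete if and only if it is closed in $\bR^{n+1}$. Lindemann \cite{Li} found a compact set of
normal forms for the complete examples and deduced curvature bounds depending on $n$.
The number of moduli grows like $n^3$, so one wants to know which geometric properties all these manifolds share.

The sign of the curvature has been studied mainly in K\"ahler geometry. For a compact K\"ahler manifold $N$ of
dimension $D$, let $h_N(\omega)=\int_N\omega^D$ and let $\cK_1(N)\subset H^{1,1}(N,\bR)$ be the set of
K\"ahler classes with $h_N=1$, endowed with the metric $-\p^2h_N$. Wilson \cite{W1} asked for which $N$ the sectional
curvature $K$ of $\cK_1(N)$ satisfies\footnote{Wilson divides the metric by $D(D-1)$, so his interval is
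$[-\frac12D(D-1),0]$. For $D=3$, our value $-\frac38$ is his $-\frac94$.}
\begin{equation}\tag{W}\label{W}
-\tfrac12\le K\le 0 ,
\end{equation}
and conjectured this for Calabi--Yau manifolds. He proved it for several classes, including tori and hyper-K\"ahler manifolds, and
tested it by computer on complete intersection threefolds. Totaro \cite{T} showed that the upper bound
does not follow from the Hodge index theorem, and it turned out to fail for some elliptic Calabi--Yau
threefolds \cite{W2,TW}. Our first result is that, for cubics, both bounds are consequences of completeness.

\begin{Th}\label{mainThm}
Every complete projective special real manifold is simply connected and satisfies \eqref{W}. In particular, it is a
Hadamard manifold. Complete projective special real surfaces satisfy $-\frac38\le K\le0$. All these bounds are attained.
\end{Th}

Next we determine exactly how far \eqref{W} extends beyond the complete case. We call $\cH$ maximal if it is not
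contained in a larger projective special real manifold.

\begin{Th}\label{classThm}
For a maximal projective special real manifold $\cH$ of dimension $n$ the following are equivalent:
\begin{itemize}
\item[a)] The sectional curvature of $\cH$ is bounded.
\item[b)] $\cH$ satisfies \eqref{W}.
\item[c)] For some $0\le k\le n$ there is a complete projective special real manifold $\cH'\subset\{h'=1\}$ of
dimension $n-k$ such that $\cH$ is isomorphic to
\[ \{(y,z_1,\dots,z_k)\;|\; h'(y)-z_1^3-\dots-z_k^3=1,\ y\in\bR^{>0}\cdot\cH',\ z_i>0\}. \]
\end{itemize}
\end{Th}

The case $k=n$ is Wilson's example of constant curvature \cite[Example 2]{W1}. Divergences of the curvature
on K\"ahler cones have been analysed from the physical point of view in \cite{BMM}.

The upper bound in Theorem \ref{mainThm} is special to cubics, but the lower bound is not.

\begin{Th}\label{degThm}
Let $h$ be a G\aa rding hyperbolic polynomial of degree $D\ge 2$ whose hyperbolicity cone $U$ contains no line.
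Then the metric $-\p^2h$ on $U\cap\{h=1\}$ has sectional curvature $K\ge-\frac12$.
\end{Th}

\begin{Cor}\label{ciCor}
Let $N$ be a smooth complete intersection of ample divisors, of dimension $D\ge3$, in a product of projective
spaces, a flag manifold or an abelian variety. Then $K\ge-\frac12$ on $\cK_1(N)$. If $D=3$, then also $K\le 0$.
If $D=h^{1,1}(N)=3$, then $-\frac38\le K\le0$.
\end{Cor}

For products of three projective spaces the last statement was predicted in \cite{W1}, where the lower bound was checked
for $\bP^5\times\bP^5\times\bP^5$ and the upper bound for $\bP^3\times\bP^2\times\bP^2$; see also \cite{W2}.

For a Calabi--Yau threefold $N$, the K\"ahler cones of all birational minimal models fit together to form the extended
K\"ahler cone $\cM$, the interior of the movable cone \cite{K1,M}. On $\cM$ the role of $h_N$ is taken by the volume function,
which is piecewise cubic. The extended K\"ahler moduli space $\cM_1=\cM\cap\{\vol=1\}$ can be complete only if $\cM$ is the whole big cone.

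\begin{Th}\label{catThm}
Let $N$ be a Calabi--Yau threefold for which $\cM$ equals the big cone. Then every minimal model of $N$ satisfies
\eqref{W}, and $(\cM_1,-\p^2\vol)$ is a complete {\rm CAT(0)} space. In particular, any two of its points
are joined by a unique geodesic.
\end{Th}

Uniqueness of geodesics on such moduli spaces was conjectured by Raman and Vafa \cite{RV}; see \cite{RS} for arguments based on attractor flows.
Theorem \ref{catThm} proves it in the complete case. It applies, for instance, to the general hypersurface
of degree $(2,2,2,2)$ in $(\bP^1)^4$, for which $\cM$ has infinitely many chambers \cite{CO}.

Section \ref{statSec} collects the curvature formulas. Theorems \ref{mainThm}, \ref{classThm} and \ref{degThm} are proven in
Sections \ref{complSec}, \ref{classSec} and \ref{degSec}, respectively. Section \ref{kaehlerSec} contains the applications. There we
also show that \emph{both} inequalities in \eqref{W} fail for suitable Calabi--Yau manifolds of every dimension $D\ge3$,
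so some hypothesis on $N$ is needed. We do not obtain a characterization of all K\"ahler manifolds satisfying \eqref{W}.

\section{Statement of the problem and curvature formulas}\label{statSec}
Let $h$ be a homogeneous polynomial of degree $D\ge2$ on $V=\bR^{n+1}$, $n\ge 0$. Let $\cH(h)$ be the set of
$x\in\{h=1\}$ at which the restriction $g_x$ of $-\p^2h_x$ to $\ker dh_x$ is positive definite. Equivalently,
$h(x)=1$ and $\p^2h_x$ has one positive and $n$ negative eigenvalues.

\begin{Def}
For $D=3$, a connected open subset $\cH\subset\cH(h)$ with the metric $g$ is a {\sf projective special real manifold}.
It is {\sf maximal} if it is a connected component of $\cH(h)$. {\sf Isomorphisms} are induced by invertible linear maps of $V$.
\end{Def}

By \cite[Theorem 2.5]{CNS}, such a manifold is complete if and only if it is closed in $V$. The problem is to
decide when its curvature satisfies \eqref{W}.

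For arbitrary $D$, we define on $\{h>0\}$
\[ f:=-\log h,\qquad G:=\p^2f=-\frac{\p^2h}{h}+\frac{dh\otimes dh}{h^2},\qquad A:=-\tfrac12\,\p^3f . \]
Differentiation of $f(tx)=f(x)-D\log t$ gives
\begin{equation}\label{euler}
G_x(x,\cdot)=-df_x,\qquad G_x(x,x)=D,\qquad A_x(x,\cdot,\cdot)=G_x .
\end{equation}
Dilations preserve $G$ and $A$. Hence $(t,x)\mapsto e^tx$ is an isometry
\begin{equation}\label{product}
(\bR\times\cH(h),\;D\,dt^2+g)\longrightarrow(\bR^{>0}\cdot\cH(h),\;G).
\end{equation}
We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for $G$ and its norm, and define the vector $A(X,Y)=A_XY$ by
$\langle A(X,Y),Z\rangle=A(X,Y,Z)$. The restriction of $A$ to the tangent spaces of $\cH(h)$ is denoted by $B$. It
coincides with the restriction of $\frac12\p^3h$. The tangent vector $B(X,Y)$ is defined in the same way.
The splitting \eqref{product} and the next lemma are standard, see \cite{T}.

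\begin{Lem}\label{curvLem}
The curvature tensor of $G$ is $R(X,Y)=-[A_X,A_Y]$. For orthonormal vectors $X,Y$ tangent to $\cH(h)$,
\begin{align}
K(X,Y)&=|A(X,Y)|^2-\langle A(X,X),A(Y,Y)\rangle\label{KA}\\
&=-\frac1D+|B(X,Y)|^2-\langle B(X,X),B(Y,Y)\rangle .\label{KB}
\end{align}
\end{Lem}

\pf The Levi-Civita connection is $\nabla_X=\p_X-A_X$. For constant $X,Y$, the endomorphism $\p_X(A_Y)$ is the
sum of $2A_XA_Y$ and a term which is symmetric in $X$ and $Y$. So $R(X,Y)=-2[A_X,A_Y]+[A_X,A_Y]$. This gives
\eqref{KA}, because $\cH(h)$ is totally geodesic by \eqref{product}. By \eqref{euler}, tangent vectors at $x$ satisfy
$A(X,Y)=\frac1D\langle X,Y\rangle x+B(X,Y)$, which gives \eqref{KB}. \qed

\begin{Def}
The polynomial $h$ is {\sf G\aa rding hyperbolic} with respect to $x$ if $h(x)>0$ and $t\mapsto h(tx+X)$ has only real roots for every
$X\in V$. The component $U$ of $\{h>0\}$ which contains $x$ is its {\sf hyperbolicity cone}.
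\end{Def}

This is stronger than hyperbolicity in the sense of \cite{CDL}, which means $\cH(h)\neq\emptyset$. We will use
the following results of G\aa rding \cite{Ga}, see also \cite{Gu}. The cone $U$ is convex and $h$ is G\aa rding hyperbolic with respect to each
of its points. The same is true of $\p_Lh$ for $L\in U$, with a cone containing $U$. On $U$, the form $G$ is positive semi-definite,
and its kernel is the largest linear subspace of $\overline U$. In particular, $G$ is definite on all of $U$ if it is definite at one point.

\section{Curvature of complete projective special real manifolds}\label{complSec}
In this section and the next, $D=3$. For $x\in\cH$ we put
\[ \beta(x):=\max\{B(X,X,X)\;|\;X\in T_x\cH,\ |X|=1\}. \]
By a theorem of Banach \cite{Ba}, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. So
\begin{equation}\label{banach}
|B(X,Y)|\le\beta\,|X|\,|Y| .
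\end{equation}

\begin{Lem}\label{critLem}
Let $e\in T_x\cH$ be a unit vector with $B(e,e,e)=\beta$. Then $B(e,e)=\beta e$, and there is an orthonormal basis
$e,Y_2,\dots,Y_n$ of $T_x\cH$ such that
\[ B(e,Y_i)=\mu_iY_i,\qquad \mu_i\le\tfrac12\beta,\qquad K(e,Y_i)=-\tfrac13-\mu_i(\beta-\mu_i). \]
\end{Lem}

\pf For a unit vector $Y\perp e$, evaluate the cubic form $B$ on $e\cos\theta+Y\sin\theta$. At $\theta=0$ the first
derivative is $3B(e,e,Y)$ and the second is $6B(e,Y,Y)-3\beta$. The first vanishes and the second is non-positive.
Now diagonalize the symmetric endomorphism $B(e,\cdot)$ and use \eqref{KB}. \qed

We state the next lemma for functions which need not be polynomials, with a view to Theorem \ref{catThm}.

\begin{Lem}\label{rayLem}
Let $v$ be a positive $C^2$-function on an open cone $U$, homogeneous of degree $3$, which tends to zero at $\p U$. Assume
that $G=-\p^2\log v\ge0$. If $dv_x(X)=0$ and $G_x(X,X)>0$, then there is $t_0\in(0,\infty)$ such that
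$x+tX\in U$ for $0\le t<t_0$ and $v(x+tX)\to0$ as $t\to t_0$.
\end{Lem}

\pf With $f=-\log v$ we have $\p^2(v^{1/3})=-\frac13v^{1/3}(G-\frac13df\otimes df)$. This is negative semi-definite by
the first two identities in \eqref{euler} and the Cauchy--Schwarz inequality. So $\psi(t)=v(x+tX)^{1/3}$ is positive and concave as long as the
ray stays in $U$. Since $\psi'(0)=0$ and $\psi''(0)<0$, the ray must leave $U$. \qed

Up to normalization, the estimate in the following proposition is contained in \cite[Theorem 1.1]{Li}.

\begin{Prop}\label{betaProp}
The cubic $h$ is G\aa rding hyperbolic with respect to $x\in\cH$ if and only if $\beta(x)^2\le\frac16$. If $\cH$ is
complete, this holds for all $x\in\cH$.
\end{Prop}

\pf Let $X\in T_x\cH$ be a unit vector and $b=B(X,X,X)$. Then
\begin{equation}\label{line}
h(x+tX)=1-\tfrac12t^2+\tfrac13bt^3 .
\end{equation}
The polynomial $h(tx+X)=t^3-\frac12t+\frac13b$ has discriminant $\frac12-3b^2$. This proves the first claim.
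For $b>0$ the minimum of \eqref{line} on $[0,\infty)$ is $1-\frac1{6b^2}$. Hence
\begin{equation}\label{inf}
\inf_{t\ge0}h(x+tX)\le0\quad\Longrightarrow\quad b\le\tfrac1{\sqrt6}.
\end{equation}
If $\cH$ is complete, then it is closed, so $U=\bR^{>0}\cdot\cH$ is a component of $\{h>0\}$.
Lemma \ref{rayLem} with $v=h$ shows that \eqref{inf} applies to every $X$. \qed

\pf (of Theorem \ref{mainThm}) By Proposition \ref{betaProp}, $\bR^{>0}\cdot\cH\cong\bR\times\cH$ is a hyperbolicity cone. It is
therefore convex, and $\cH$ is contractible. Let $X,Y\in T_x\cH$ be orthonormal. Equations \eqref{KB} and \eqref{banach} give
\[ K(X,Y)\ge-\tfrac13-\beta^2\ge-\tfrac12 . \]
The unit vectors $X_\pm=(X\pm Y)/\sqrt2$ satisfy $2B(X_+,X_-)=B(X,X)-B(Y,Y)$. So \eqref{KB} can be written as
\begin{equation}\label{Kup}
K(X,Y)=-\tfrac13+|B(X,Y)|^2+|B(X_+,X_-)|^2-\tfrac14|B(X,X)+B(Y,Y)|^2 ,
\end{equation}
which is at most $-\frac13+2\beta^2\le0$. If $n=2$, Lemma \ref{critLem} gives $K\ge-\frac13-\frac14\beta^2\ge-\frac38$.

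It remains to show that the bounds are attained. For $h=xyz$ the metric $G$ is flat.
For $h(t,y)=t\,q(y)$, with $q$ a quadratic form of signature $(1,n-1)$ and $n\ge3$, the metric $G$ has the factor
$-\p^2\log q$. This factor contains planes with $K=-\frac12$, by \eqref{KB} with $D=2$. For $h=x(xy-z^2)$ at the point $(1,1,0)$, take
$X=(-1,2,0)/\sqrt6$ and $Y=(0,0,1)/\sqrt2$. Then $B(X,X)=2B(Y,Y)=X/\sqrt6$ and $B(X,Y)=Y/(2\sqrt6)$, so $K=-\frac38$. \qed

\section{Classification of manifolds of bounded curvature}\label{classSec}
For a projective special real manifold $\cH'\subset\{h'=1\}\subset\bR^n$ with metric $g'$, we define
\[ E(\cH'):=\{(y,z)\in\bR^n\times\bR\;|\;h'(y)-z^3=1,\ y\in\bR^{>0}\cdot\cH',\ z>0\}. \]
The manifold in Theorem \ref{classThm} c) is obtained from $\cH'$ by applying $E$ exactly $k$ times.

\begin{Lem}\label{extLem}
$E(\cH')$ is a projective special real manifold, isometric to $\bR^{>0}\times\cH'$ with the metric
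$\frac83dr^2+\cosh^2\!r\;g'$. If $\cH'$ satisfies \eqref{W}, then so does $E(\cH')$. If $E(\cH')$ has bounded curvature, then so
does $\cH'$.
\end{Lem}

\pf Write $y=\rho\,p$ with $p\in\cH'$, so that $\rho^3-z^3=1$. The negative Hessian of $h'-z^3$ restricts to
$-6\rho\,d\rho^2+6z\,dz^2+\rho^3g'$. The substitution $\rho^{3/2}=\cosh r$, $z^{3/2}=\sinh r$ gives the stated metric.
Suppose that $\dim\cH'\ge2$. Every tangent plane is spanned by vectors $X$ and $Y\cos\theta+\nu\sin\theta$, where $X,Y$ are orthonormal and tangent
to $\cH'$, and $\nu$ is the unit vector in the $r$-direction. By the curvature formula for warped products, this plane has curvature
\[ K=-\frac38+\frac{\cos^2\theta}{\cosh^2r}\Big(K'(X,Y)+\frac38\Big). \]
This is a convex combination of $-\frac38$ and $K'(X,Y)$, which proves the second claim. Taking $\theta=0$ and fixing $r$ proves the
third. If $\dim\cH'=1$, then $K=-\frac38$, and if $\dim\cH'=0$ there is nothing to prove. \qed

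The main step is to show that the curvature can stay bounded near a boundary point only if a cube splits off from $h$.

\begin{Prop}\label{splitProp}
Let $\cH$ be a maximal projective special real manifold. Suppose that $x_j\in\cH$ converges to a point $x_0\in V\setminus\cH$, and
that the sectional curvatures at the points $x_j$ are uniformly bounded. Then $\cH$ is isomorphic to $E(\cH')$ for
a maximal projective special real manifold $\cH'$.
\end{Prop}

\pf We use the constant trilinear form $T:=\frac12\p^3h$. It satisfies
\begin{equation}\label{T}
T(x,x,x)=3h(x),\qquad T(x,x,\cdot)=dh_x,\qquad T(x,\cdot,\cdot)=\tfrac12\p^2h_x ,
\end{equation}
and restricts to $B$ on the tangent spaces of $\cH$. Since $\p^2h$ is non-degenerate on $\cH$,
\begin{equation}\label{nokernel}
T(Z,\cdot,\cdot)\neq0\qquad\text{for all }Z\neq0 .
\end{equation}
Let $G_j$, $|\cdot|_j$ and $\beta_j$ refer to the point $x_j$, and fix a Euclidean norm $\|\cdot\|$ on $V$. As $h(x_0)=1$, the forms
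$G_j$ converge to $G_0:=G_{x_0}\ge0$. The form $G_0$ is degenerate, because $\cH$ is maximal and $x_0\notin\cH$.

\emph{Step 1: $\beta_j\to\infty$.} Otherwise, \eqref{T} and \eqref{banach} give a constant $c$ such that
$|T(Z,a,b)|\le c\,|Z|_j|a|_j|b|_j$ along a subsequence, for all $Z,a,b\in V$. Taking $0\ne Z\in\ker G_0$, we obtain $T(Z,\cdot,\cdot)=0$ in the
limit. This contradicts \eqref{nokernel}.

\emph{Step 2: there are $Z\in V$ and $0\neq\ell\in V^*$ with $T(Z,\cdot,\cdot)=\ell\otimes\ell$ and $\ell(x_0)=0$.}
Apply Lemma \ref{critLem} at $x_j$ and denote the maximizing vector by $e_j$. Since $\beta_j-\mu_i\ge\frac12\beta_j$, we have
\[ |\mu_i|\le\frac{2}{\beta_j}\Big|K(e_j,Y_i)+\frac13\Big| , \]
so the $\mu_i$ are bounded independently of $j$. Consider the matrix of $T(e_j,\cdot,\cdot)$ in the $G_j$-orthonormal basis
$x_j/\sqrt3,e_j,Y_2,\dots,Y_n$. Its only entries which can be nonzero are $\beta_j$, the $\mu_i$, and $T(e_j,e_j,x_j/\sqrt3)=-1/(2\sqrt3)$. Thus
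\begin{equation}\label{rankone}
T(e_j,\cdot,\cdot)=\beta_j\,G_j(e_j,\cdot)\otimes G_j(e_j,\cdot)+S_j,\qquad |S_j(a,b)|\le c\,|a|_j|b|_j\le c'\|a\|\|b\| ,
\end{equation}
with constants independent of $j$. From $T(e_j,e_j,e_j)=\beta_j\to\infty$ we get $\|e_j\|\to\infty$. Passing to a subsequence,
we may assume that $e_j/\|e_j\|$ converges to a vector $Z\neq0$. Dividing \eqref{rankone} by $\|e_j\|$, we see that $T(Z,\cdot,\cdot)$ is a
limit of positive semi-definite forms of rank one. So it equals $\ell\otimes\ell$, and $\ell\ne0$ by \eqref{nokernel}.
Moreover, $G_0(Z,Z)=\lim\|e_j\|^{-2}=0$. Hence $Z\in\ker G_0$ and
\[ \ell(x_0)^2=dh_{x_0}(Z)=G_0(x_0,Z)=0 . \]

\emph{Step 3: $\ell(Z)\ne0$.} For $x\in\cH$ we have $dh_x(Z)=\ell(x)^2$ and $\p^2h_x(Z,\cdot)=2\ell(x)\ell$.
In particular, $\ell(x)\neq0$. Suppose that $\ell(Z)=0$. Then, for all $a\in V$,
\[ G_x(Z,Z)=\ell(x)^4,\qquad G_x(Z,a)=-2\ell(x)\ell(a)+\ell(x)^2dh_x(a). \]
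The Cauchy--Schwarz inequality at $x=x_j$ now gives
\[ 2|\ell(a)|\le|\ell(x_j)|\,\big(|a|_j+|dh_{x_j}(a)|\big)\longrightarrow0 , \]
which contradicts $\ell\neq0$.

\emph{Step 4: conclusion.} By Step 3, $V=\ker\ell\oplus\bR Z$. For $y\in\ker\ell$ we have $h(y+tZ)=h(y)+\frac13\ell(Z)^2t^3$. So
$h=h'(y)-z^3$, where $h'=h|_{\ker\ell}$ and $z$ is a multiple of $\ell$. The function $z$ has no zero on $\cH$ and
$z(x_0)=0$. Near $x_0$ we therefore have $\p^2h'_y(y,y)=6h'(y)>0$. Since $\p^2h=\p^2h'-6z\,dz^2$ has only one positive eigenvalue on $\cH$,
it follows that $z(x_j)>0$ for large $j$, and so $z>0$ on $\cH$. Counting eigenvalues again, we see that
\[ \bR^{>0}\times\cH(h')\longrightarrow\cH(h)\cap\{z>0\},\qquad (z,p)\mapsto\big((1+z^3)^{1/3}p,\,z\big), \]
is a diffeomorphism. The component $\cH$ corresponds to a component $\cH'$ of $\cH(h')$. \qed

\pf (of Theorem \ref{classThm}) Theorem \ref{mainThm} and Lemma \ref{extLem} show that c) implies b), and b) implies a). We prove that
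a) implies c) by induction on $n$. If $\cH$ is closed, which is the case for $n=0$, then it is complete and we take $k=0$. Otherwise
$\cH\cong E(\cH')$ by Proposition \ref{splitProp}. Here $\cH'$ is maximal, has dimension $n-1$, and has bounded curvature by Lemma
\ref{extLem}. So the induction hypothesis applies to $\cH'$. \qed

\begin{Rem}
{\rm The complete curves are defined by $x^2y$ and $x(x^2-y^2)$, see \cite{CHM}. So the maximal surfaces of bounded curvature are the complete
surfaces listed in \cite[Theorem 1]{CDL}, together with three incomplete surfaces of constant curvature $-\frac38$. The latter are defined by
$x^2y-z^3$, $x(x^2-y^2)-z^3$ and $x^3-y^3-z^3$.}
\end{Rem}

\section{The lower bound in arbitrary degree}\label{degSec}
Let $h$ and $U$ be as in Theorem \ref{degThm}, and fix $x\in U$ with $h(x)=1$. The known estimate $|A(X,X,X)|\le|X|^3$
of G\"uler \cite{Gu} gives only $K\ge-1$ when inserted in \eqref{KA}. We need the following stronger inequality.

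\begin{Lem}\label{keyLem}
Every unit vector $X\in(V,G_x)$ satisfies
\[ |A(X,X)|^2\le\tfrac12\big(1+A(X,X,X)^2\big). \]
\end{Lem}

\pf We use the theorem of Helton and Vinnikov \cite{HV}, in the form given in \cite{LPR}: a homogeneous polynomial of degree $D$ in $(r,s,t)$
which is G\aa rding hyperbolic with respect to $(1,0,0)$, and equal to $1$ there, can be written as $\det(r\mathbf 1+sP+tQ)$ with real symmetric
$D\times D$ matrices $P,Q$. We apply it to $h(rx+sX+tW)$, where $W:=A(X,X)$. The expansion
$-\log\det(\mathbf 1+M)=-\tr M+\frac12\tr M^2-\frac13\tr M^3+\dots$ shows that
\[ 1=\tr P^2,\qquad A(X,X,X)=\tr P^3,\qquad |W|^2=\tr Q^2,\qquad A(X,X,W)=\tr P^2Q . \]
Hence $|W|^2=\tr P^2Q\le(\tr P^4)^{1/2}|W|$, that is, $|W|^2\le\tr P^4$. Let $\lambda_i$ be the eigenvalues of $P$ and $p_k=\tr P^k$. The identity
\[ p_2^3+p_3^2-2p_2p_4=\sum_{i<j}\lambda_i^2\lambda_j^2(\lambda_i+\lambda_j)^2+6\sum_{i<j<k}\lambda_i^2\lambda_j^2\lambda_k^2 , \]
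together with $p_2=1$, gives $2p_4\le1+p_3^2$. \qed

\pf (of Theorem \ref{degThm}) Let $X,Y$ be orthonormal and put
\[ a=A(X,X,X),\quad b=A(X,Y,Y),\quad a'=A(Y,Y,Y),\quad b'=A(Y,X,X). \]
Projecting onto the plane spanned by $X$ and $Y$, we find
\[ |A(X,Y)|^2\ge b^2+b'^2,\qquad |A(X,X)-A(Y,Y)|^2\ge(a-b)^2+(a'-b')^2 . \]
By \eqref{KA} and Lemma \ref{keyLem},
\begin{align*}
K(X,Y)&=|A(X,Y)|^2+\tfrac12|A(X,X)-A(Y,Y)|^2-\tfrac12|A(X,X)|^2-\tfrac12|A(Y,Y)|^2\\
&\ge b^2+b'^2+\tfrac12(a-b)^2+\tfrac12(a'-b')^2-\tfrac12-\tfrac14(a^2+a'^2)\\
&=-\tfrac12+\big(\tfrac12a-b\big)^2+\big(\tfrac12a'-b'\big)^2+\tfrac12(b^2+b'^2)\;\ge\;-\tfrac12 .
\end{align*}
\qed

\begin{Rem}
{\rm The bound is attained in every degree by $t^{D-2}q(y)$, with $q$ as in Section \ref{complSec}. The inequality $K\le0$ fails in every degree
$D\ge4$. Indeed, along the ray through $(1,1,1)$ the polynomials $xyz(x+y+z)^{D-3}$ and $xyz$ have the same tensors $G$ and $A$ on the plane
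$x+y+z=0$. By \eqref{KB}, the first one has $K=\frac13-\frac1D>0$ there. Quartics with positive curvature were found in \cite{T}.}
\end{Rem}

\section{Curvature of K\"ahler cones}\label{kaehlerSec}
By the Hodge index theorem, $\cK_1(N)$ is a connected open subset of $\cH(h_N)$. By a Calabi--Yau manifold we mean a
projective manifold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$.

\subsection{Complete intersections}
\begin{Prop}\label{ciProp}
Let $M$ be a compact K\"ahler manifold such that $h_M$ is G\aa rding hyperbolic with respect to a K\"ahler class $\omega$. Let $N\subset M$ be a smooth
connected complete intersection of divisors with nef classes $L_1,\dots,L_r$, of dimension $D\ge3$. Assume that the restriction
$H^{1,1}(M,\bR)\to H^{1,1}(N,\bR)$ is surjective. Then the conclusions of Corollary \ref{ciCor} hold for $N$.
\end{Prop}

\pf The K\"ahler cone of $M$ is connected and $h_M>0$ on it, so it lies in the hyperbolicity cone. Therefore
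$\p_{L_1+\e\omega}\cdots\p_{L_r+\e\omega}h_M$ is G\aa rding hyperbolic with respect to $\omega$ for $\e>0$. As $\e\to0$, this polynomial
converges to a positive multiple of the pull-back of $h_N$, which is positive at $\omega$. By the continuity of roots and the surjectivity
assumption, $h_N$ is G\aa rding hyperbolic with respect to $\omega|_N$. Its hyperbolicity cone $U$ contains the K\"ahler cone of $N$, so $G$ is definite on $U$ and
Theorem \ref{degThm} applies. If $D=3$, then $U\cap\{h_N=1\}$ is a closed, hence complete, projective special real manifold and Theorem
\ref{mainThm} applies. \qed

\pf (of Corollary \ref{ciCor}) For a flag manifold $M$, in particular for a product of projective spaces, $h_M$ is a product of real linear forms, by the Weyl dimension formula.
For an abelian variety it is a multiple of the determinant on Hermitian matrices. These polynomials are G\aa rding hyperbolic with respect to K\"ahler classes.
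The restriction map is bijective by the Lefschetz hyperplane theorem. \qed

\subsection{Extended K\"ahler cones of Calabi--Yau threefolds}
Let $N$ be a Calabi--Yau threefold and $V=H^2(N,\bR)$. We recall some known facts. The minimal models $N_i$ of $N$, each taken together with a birational map
to $N$, are smooth and isomorphic to $N$ in codimension one \cite{Ko}. Their nef cones, called chambers, have disjoint interiors in $V$ and cover $\cM$.
Inside the big cone this decomposition is locally finite and locally polyhedral. Two chambers with a common wall in $\cM$ are related by
the flop of an extremal ray \cite{K1,K2}. The function $\vol:V\to\bR$ is continuous, is positive exactly on the big cone, and
coincides with $h_i:=h_{N_i}$ on the $i$-th chamber \cite[Section 2.2]{La}. In particular, a boundary point of $\cM$ inside the big cone
lies at finite distance, so the hypothesis of Theorem \ref{catThm} is necessary for completeness.

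The next lemma is well known, cf.\ \cite{M}. We include the proof because the sign is essential for us.

\begin{Lem}\label{flopLem}
Let the chambers of $N_1$ and $N_2$ have a common wall in $\cM$. Let $\ell\in V^*$ vanish on the wall and be positive on the ample cone of $N_2$. Then
$h_2-h_1=c\,\ell^3$ with $c\ge0$.
\end{Lem}

\pf Let $N_1\to\bar N\leftarrow N_2$ be the two small contractions. The hyperplane $\ker\ell$ is spanned by pull-backs of very ample divisors on
$\bar N$. These can be chosen disjoint from the contracted curves. So the two trilinear intersection forms agree as soon as one argument lies in $\ker\ell$,
and $h_2-h_1=c\,\ell^3$.

Let $L_2$ be a general very ample divisor on $N_2$ and $L_1$ its transform on $N_1$. Then $-L_1$ is ample over $\bar N$.
Choose a common resolution which is an isomorphism away from the contracted curves, and denote the pull-backs by $\tilde L_1,\tilde L_2$. We have
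$\tilde L_1=\tilde L_2+F$ with $F$ effective and exceptional over both $N_1$ and $N_2$. Therefore
\[ L_1^3-L_2^3=F\cdot(\tilde L_1^2+\tilde L_1\tilde L_2+\tilde L_2^2)=F\cdot\tilde L_1\cdot\tilde L_2\le0, \]
because $-\tilde L_1$ and $\tilde L_2$ are nef on each component of $F$. \qed

Any two chambers containing a given point of $\cM$ are connected by a chain of walls through that point. By Lemma \ref{flopLem}, $\vol$ is thus
of class $C^2$ on $\cM$, with locally Lipschitz Hessian. From now on $f$, $G$ and $A$ refer to $\vol$ in place of $h$, with $A$ defined off the walls.
We have $G>0$ in the interior of each chamber, and so $G\ge0$ on $\cM$.

\medskip
\pf (of Theorem \ref{catThm}) \emph{Step 1: each $h_i$ is G\aa rding hyperbolic.} Let $x\in\cM_1$ be an interior point of the $i$-th chamber.
For a dense set of unit vectors $X\in T_x\cM_1$, the ray $x+tX$ avoids the countably many faces of codimension at least two in $\cM$. By Lemma \ref{flopLem}, crossing a
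wall at the time $t_1$ adds a term $c\,(t-t_1)^3$ with $c\ge0$ to the polynomial which represents $\vol(x+tX)$. Consequently,
\begin{equation}\label{dominate}
\vol(x+tX)\ge h_i(x+tX)\qquad\text{as long as } t\ge 0 \text{ and } x+tX\in\cM .
\end{equation}
By hypothesis $\vol$ vanishes on $\p\cM$. Lemma \ref{rayLem} and \eqref{dominate} give $\inf_{t\ge0}h_i(x+tX)\le0$. By \eqref{inf} and density, $\beta(x)^2\le\frac16$.
Proposition \ref{betaProp} shows that $h_i$ is G\aa rding hyperbolic with respect to $x$. The intersection of the closed chamber with $\cM$ is convex and $h_i>0$ on it, so
it lies in the hyperbolicity cone of $h_i$. It follows that $G$ is positive definite on all of $\cM$. As in Proposition \ref{ciProp}, Theorem \ref{mainThm} gives \eqref{W} on $\cK_1(N_i)$.

\emph{Step 2: completeness.} For $x$ and $X$ as in Step 1, equation \eqref{line} gives $h_i(x+tX)>0$ for $0\le t\le1$. So $x+X\in\cM$ by \eqref{dominate}.
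By continuity, $x\pm X\in\overline{\cM}$ for all $x\in\cM_1$ and all unit vectors $X\in T_x\cM_1$. Fix an ample class $\omega$ on $N$. The linear form
$\lambda(y)=y\cdot\omega^2$ is positive on $\overline{\cM}\setminus\{0\}$. Hence $|\lambda(X)|\le\lambda(x)$, which means that $\log\lambda$ is $1$-Lipschitz on $\cM_1$.
The sets $\cM_1\cap\{\lambda\le c\}$ are compact, so $\cM_1$ is complete. By \eqref{product}, $(\cM,G)\cong\bR\times\cM_1$ is complete as well.

\emph{Step 3: $(\cM,G)$ is locally {\rm CAT(0)}.} For $y\in\cM$ let $\cA_y$ be the set of symmetric trilinear forms $C$ on $V$ such that
\[ C(y,\cdot,\cdot)=G_y,\qquad |C(X,X,X)|\le\tfrac1{\sqrt6}|X|^3\quad\text{for all }X\perp y , \]
where norms and orthogonality refer to $G_y$. This set is compact and convex. It depends continuously on $y$, since the pairs $(y,G_y)$ at
nearby points are related by a linear map close to the identity. For $C\in\cA_y$, the algebraic curvature tensor $-[C_X,C_Y]$ vanishes if $X=y$. The estimates
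in the proof of Theorem \ref{mainThm} use only the two displayed conditions. They show that all sectional curvatures of this tensor lie in $[-\frac12,0]$.
By Step 1, $A_y\in\cA_y$ for almost every $y$.

Fix $x\in\cM$ and a compact neighbourhood of $x$ in $\cM$. Let $f_\e$ be the convolution of $f$ with a non-negative mollifier supported in the ball of radius $\e$. On this neighbourhood,
$G_\e=\p^2f_\e$ converges uniformly to $G$. The form $-\frac12\p^3f_\e(y)$ is an average of forms $A_{y'}$ with $\|y'-y\|\le\e$. By convexity, its distance from $\cA_y$ tends to
zero uniformly in $y$. The formula for $R$ in Lemma \ref{curvLem} holds for every Hessian metric. So the sectional curvatures of $G_\e$ lie in $[-1,\delta_\e]$ for small $\e$, where $0<\delta_\e\to0$.

The metrics $G_\e$ are uniformly equivalent to a Euclidean metric, so their injectivity radii near $x$ have a common positive lower bound \cite{CGT}.
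Hence, for some $r>0$ independent of $\e$, the closed $G_\e$-ball of radius $r$ about $x$ is convex and CAT$(\delta_\e)$. These balls converge in the Gromov--Hausdorff sense to the closed
$G$-ball of radius $r$, which is therefore CAT(0), see \cite[II.3.10]{BH}.

Finally, $\cM$ is convex and thus simply connected. By the Cartan--Hadamard theorem \cite[II.4.1]{BH}, $(\cM,G)$ is CAT(0), and so is its factor $\cM_1$. \qed

\subsection{Calabi--Yau manifolds which violate both bounds}
Positive curvature was observed for Weierstra{\ss} fibrations over Hirzebruch surfaces in \cite{W2,TW}. Over a base with a larger Picard group, the lower bound
fails too.

\begin{Prop}
For every $D\ge3$ there are a Calabi--Yau manifold $N$ of dimension $D$ and a point of $\cK_1(N)$ at which one tangent plane has $K>0$ and another has $K<-\frac12$.
\end{Prop}

\pf Let $S$ be the blow-up of $\bP^2$ in two points, with canonical class $K_S$, and let $\kappa=K_S^2=7$. Let $\pi:N\to S$ be a very general Calabi--Yau Weierstra{\ss} fibration with zero section
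$\sigma$. Then $N$ is smooth and $H^2(N,\bR)=\bR\sigma\oplus\pi^*H^2(S,\bR)$, see \cite{MV}. The class $L=\sigma-\pi^*K_S$ is trivial on $\sigma$, nef and $\pi$-ample. We write classes as
\[ \omega=(u-s)L+\pi^*(m-sK_S),\qquad m\in K_S^\perp\cong\bR^2 . \]
Such a class is K\"ahler if $u>s>0$ and $m=0$. From $L^2=-L\cdot\pi^*K_S$ we obtain
\[ h_N=\kappa(u^3-s^3)-3(u-s)\|m\|^2,\qquad\text{where }\|m\|^2:=-m\cdot m . \]
At a point of $\cK_1(N)$ with $m=0$, the tangent space is the orthogonal sum of $K_S^\perp$ and the line spanned by $v=s^2\p_u+u^2\p_s$. For $Y\in K_S^\perp$,
\begin{align*}
g(v,v)&=6us, & B(v,v,v)&=-3(u^3+s^3),\\
g(Y,Y)&=6(u-s)\|Y\|^2, & B(v,Y,Y)&=3(u^2-s^2)\|Y\|^2,
\end{align*}
and $B(v,v,Y)=B(Y,Y,Y)=0$. Let $Y,Y'$ be a basis of $K_S^\perp$ and $w:=\frac us+\frac su>2$. Formula \eqref{KB} gives
\[ K(v,Y)=\frac{(w-2)(w+4)}{24}>0,\qquad K(Y,Y')=-\frac12-\frac{w-2}{24}<-\frac12 . \]
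Both expressions are unbounded as $s\to0$, in accordance with Theorem \ref{classThm}.

For $D>3$, take a very general Calabi--Yau Weierstra{\ss} fibration $N'$ over $S\times\bP^{D-3}$. A very general fibre of $N'\to\bP^{D-3}$ is a threefold $N$ as above. So the
Mordell--Weil rank of $N'$ is zero, like that of $N$. All elliptic fibres are irreducible, and therefore $H^2(N',\bR)\cong H^2(N,\bR)\oplus\bR\eta$, where $\eta$ is the hyperplane class of $\bP^{D-3}$. If $\omega$ is ample on $N$ as above, then
$\omega+\tau\eta$ is ample for large $\tau$, and
\[ \lim_{\tau\to\infty}\tau^{3-D}\,h_{N'}(\omega+\tau y\,\eta)=\tbinom D3\,y^{D-3}\,h_N(\omega) \]
as polynomials in $(\omega,y)$. The metric $G$ of the limit is the product of a line and the metric $G$ of $h_N$. Hence both strict inequalities persist for large $\tau$.
By \eqref{product}, they then also hold for suitable planes tangent to $\cK_1(N')$. \qed

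\noindent\underline{\textbf{Open problem:}} \emph{Does $K\ge-\frac12$ hold for every compact K\"ahler manifold $N$ of dimension $D\ge4$ for which
$\cK_1(N)$ is complete?}

\end{document}
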